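\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Landau damping at the two-stream threshold]{Nonlinear Landau damping in $\R^3$ at the threshold of the two-stream instability}
\author{Claude}
\date{Autonomous unpublished manuscript}

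\begin{abstract}
We study the Vlasov--Poisson system in $\R^3$ near two counter-streaming beams with Poisson (Lorentzian) velocity profiles. These equilibria are linearly unstable exactly when the drift speed $u$ exceeds $1$. We prove that for every $u\le1$ small neutral perturbations give global solutions that scatter, and that the smallness condition and the decay estimates do not depend on $u$. In particular, nonlinear Landau damping holds at the marginally stable equilibrium $u=1$.

At the threshold the plasma does not screen in the direction of the beams, and the damping is unusually slow. We show that the electric field is asymptotic to an explicit, non-oscillating, self-similar field of size $t^{-2}$, whose width is $t^{1/3}$ along the beams and $t^{2/3}$ across them.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

When two populations of electrons drift through each other fast enough, small electrostatic fluctuations grow exponentially. This is the two-stream instability. If the drift is slow compared with the thermal spread, one expects the fluctuations to be Landau damped \cite{Lan} instead. The criterion of Penrose \cite{Pen} locates the transition for the linearized equation. It does not say whether the damping survives the nonlinearity at the transition itself, or whether the basin of attraction shrinks to a point as the transition is approached. We answer both questions for a standard family of beams.

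We consider electrons in $\R^3$ on a fixed uniform background of ions. In normalized units their distribution $F(t,x,v)$ solves the Vlasov--Poisson system
\begin{equation}\label{VP}
\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=0,\qquad E=\nabla\Delta^{-1}\Big(\int_{\R^3}F\,dv-1\Big).
\end{equation}
For $u\ge0$ we have the homogeneous equilibrium
\begin{equation}\label{M}
M(v)=\frac{M_0(v-ue_1)+M_0(v+ue_1)}2,\qquad M_0(v)=\frac1{\pi^2(1+|v|^2)^2}.
\end{equation}
Write $v=(v_1,v_\perp)$. The marginal $m(v_1)=\int M\,dv_\perp$ is the average of two Lorentzians. The integral whose sign decides stability in Penrose's criterion is
\[
\int_\R\frac{m'(v_1)}{v_1}\,dv_1=\frac{u^2-1}{(u^2+1)^2}.
\]
Thus the threshold is $u=1$. The perturbation $f=F-M$ satisfies
\begin{equation}\label{eqf}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=-E\cdot\nabla_vM,\qquad E=\nabla\Delta^{-1}\rho,\qquad\rho=\int_{\R^3}f\,dv.
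\end{equation}

\subsection{Main results}
We write $\ip{t}=1+t$ for $t\ge0$ and $\ip{v}=(1+|v|^2)^{1/2}$ for $v\in\R^3$. For initial data $f_0\in C^1(\R^3\times\R^3)$ let
\[
f_0^*(x):=\sup_{v\in\R^3}\ip{v}^5\big(|f_0(x,v)|+|\nabla_{x,v}f_0(x,v)|\big).
\]

\begin{theorem}\label{thm1}
There is $\bar\eps>0$ with the following property. Assume that $0\le u\le1$ and
\begin{equation}\label{data}
\iint f_0\,dx\,dv=0,\qquad\|f_0^*\|_{L^\infty}+\|\ip{x}f_0^*\|_{L^1}\le\eps_0\le\bar\eps.
\end{equation}
Then \eqref{eqf} has a unique global $C^1$ solution with $f(0)=f_0$ and $E\in C([0,\infty);L^2\cap C^1_b)$. It satisfies
\begin{equation}\label{decay}
\ip{t}^2\|E(t)\|_{L^\infty}+\ip{t}^{7/3}\|\nabla E(t)\|_{L^\infty}\lesssim\eps_0,
\end{equation}
and there is $f_\infty\in L^2_{x,v}$ such that
\begin{equation}\label{scat}
\|f(t,x+tv,v)-f_\infty(x,v)\|_{L^2_{x,v}}\lesssim\eps_0\ip{t}^{-1/7}.
\end{equation}
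Neither $\bar\eps$ nor the implicit constants depend on $u$.
\end{theorem}

Our second result gives the leading term of the field at the threshold. For $A\in\mathbb C$ and $y\in\R^3$ define
\begin{equation}\label{profile}
\mathcal E_A(y):=\frac1{\pi^2}\,\Im\Big(A\int_0^\infty\kappa^2e^{iy_1\kappa-\kappa|y_\perp|^2/2-2\kappa^3}\,d\kappa\Big).
\end{equation}

\begin{theorem}\label{thm2}
If $u=1$ in Theorem \ref{thm1}, then there is $A\in\mathbb C$ such that
\begin{equation}\label{asym}
\lim_{t\to\infty}\ \sup_{x\in\R^3}\Big|t^2E(t,x)-\mathcal E_A\Big(\frac{x_1}{t^{1/3}},\frac{x_\perp}{t^{2/3}}\Big)e_1\Big|=0.
\end{equation}
Moreover
\begin{equation}\label{amp}
|A-A_0|\lesssim\eps_0^{1.001},\qquad\text{where}\quad A_0:=\int_0^\infty\Big(\iint f_0(x,v)e^{-i\sigma v_1}\,dx\,dv\Big)d\sigma.
\end{equation}
\end{theorem}

\begin{remark}
(1) The range of $u$ is the full range of linear stability. For $u>1$ there are data satisfying \eqref{data} whose linearized evolution grows exponentially (Remark \ref{unstable}).

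(2) The rate $t^{-2}$ is attained by nonlinear solutions. If $f_0=\eps v_1e^{-|x|^2-|v|^2}$ with $\eps>0$ small, then $M+f_0>0$ and $A_0=-i\pi^3\eps$. Hence $A\ne0$ and $\mathcal E_A\not\equiv0$. For comparison, when $u=0$ the field of smooth, localized, neutral data decays like $t^{-3+}$ \cite{NWZ}.

(3) We use the explicit form of $M$ to solve the linearized equation, and we do not treat Maxwellian beams. Neutrality is used once, to bound the free plasma oscillation in Section \ref{seclin}. We do not treat data with a net charge.
\end{remark}

\subsection{Earlier work}

\subsubsection{Strictly stable equilibria}
On the torus, nonlinear Landau damping was proved by Mouhot--Villani \cite{MV}; see also \cite{BMM1,GNR}. For the screened system in the whole space it was proved by Bedrossian--Masmoudi--Mouhot \cite{BMM2}. Han-Kwan--Nguyen--Rousset \cite{HNR1} gave a Lagrangian proof in the spirit of \cite{BD}, which was refined in \cite{HNX}. These theorems assume a strict form of the Penrose condition, and the allowed size of the data depends on the margin of stability.

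\subsubsection{The Coulomb interaction in the whole space}
Here long plasma oscillations are only weakly damped, already in the linear theory \cite{GS,BMM3,HNR2}. Ionescu--Pausader--Wang--Widmayer \cite{IPWW} proved nonlinear stability of the single beam $M_0$, without assuming neutrality. Nguyen--Wei--Zhang \cite{NWZ} found a shorter proof, with pointwise bounds, for neutral data. These two papers are the closest to ours, and both concern the case $u=0$. Ionescu--Nguyen \cite{IN} treat the Poisson equilibrium in two dimensions, Nguyen \cite{Ng} treats radial equilibria with undamped long waves, and the recent preprint \cite{Max} treats the Maxwellian. A radial equilibrium in $\R^3$ has marginals that decrease away from the origin, so these results do not approach the two-stream threshold.

\subsubsection{The threshold}
On the unstable side and in the periodic setting, Guo--Strauss \cite{GuS} proved nonlinear instability of double-humped equilibria. Crawford \cite{Cr} showed that the amplitude equations become singular at the onset of instability. A cubic damping rate, like the one we meet along the beams, also occurs for the magnetic field in the linearized Vlasov--Maxwell system \cite{HNR3}. As far as we know, Theorem \ref{thm1} is the first nonlinear damping result for \eqref{VP} at an equilibrium on the boundary of the Penrose-stable set.

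\subsection{Ideas of the proof}

\subsubsection{The slow mode}
Besides the plasma oscillations, the dispersion relation has a real root $\lambda=-q(k)$ for small $k$. When $u=1$ and $k$ is nearly parallel to $e_1$,
\[
q(k)\approx\frac{|k_\perp|^2}{2|k_1|}+2|k_1|^3.
\]
We write $E=\nabla\psi+H$, where $\psi$ is the potential of this mode. Then $\psi$ has size $t^{-5/3}$. A derivative in $x_1$ gains $t^{-1/3}$, while a derivative in $x_\perp$ or $t$ gains at least $t^{-2/3}$.

The field $H$ contains the plasma oscillations and decays faster than $\nabla\psi$. To prove this we integrate by parts in time against the oscillation, as in \cite{IPWW}, and use the equations for the first two velocity moments, as in \cite{NWZ}.

\subsubsection{The nonlinear terms}
In \cite{HNR1,NWZ} the function $t^2\|\nabla E(t)\|_{L^\infty}$ is integrable. Here it is of order $t^{-1/3}$, and estimates based only on the size of $\nabla\psi$ do not close. We use instead that $M$ is even in $v_1$, so that $\partial_{v_1}M=v_1w(v)$ with $w$ smooth. The worst source term $\partial_1\psi\,\partial_{v_1}M$ is then the derivative of $w\psi$ along the free flow, up to terms in which $\psi$ carries a derivative in $x_\perp$ or $t$. Replacing $f$ by $f+w\psi$ therefore gains a factor $t^{-1/3}$.

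We commute the new equation with $\ip{t}\nabla_x+\nabla_v$ (compare \cite{Smu}), and only afterwards straighten the characteristics as in \cite{HNR1}. In this order, only first derivatives of the flow are needed.

\subsubsection{Sharp asymptotics}
The amplitude of the slow mode is a time integral, and our $L^1$ bounds miss its convergence by a logarithm. We recover it by showing that the source in the density equation cannot concentrate in thin slabs orthogonal to the beams.

\subsection{Organization and notation}
In Section \ref{secsetup} we solve the density equation and state the main proposition. Section \ref{secprelim} contains estimates for characteristics and multipliers. The main proposition is proved in Sections \ref{secnonlin} and \ref{seclin}, and the theorems in Section \ref{secfinal}.

We write $\|\cdot\|_r$ for the norm of $L^r(\R^3_x)$ and $\wh\Phi(k)=\int e^{-ik\cdot x}\Phi\,dx$. We fix
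\[
\delta=10^{-2},\quad\eta=10^{-3},\quad\gamma=\frac1{140},\quad p_*=\frac1{1-\delta},\quad r_*=\frac1\delta,\quad\iota(r)=\frac53\Big(1-\frac1r\Big).
\]
Note that $p_*$ and $r_*$ are dual exponents. We also fix a smooth function $\zeta:\R^3\to[0,1]$, radial, equal to $1$ for $|k|\le1/4$ and supported in $|k|\le1/2$. Implicit constants are absolute unless a dependence is indicated. Except in Lemma \ref{resolvent} and Remark \ref{unstable}, we assume $0\le u\le1$.

\section{The density equation and the iteration scheme}\label{secsetup}

\subsection{The nonlinear remainder}
Let $E\in C([0,\infty);C^1_b)$ be a given vector field, and set
\[
\D_0=\partial_t+v\cdot\nabla_x,\qquad\D=\D_0+E\cdot\nabla_v.
\]
Let $f$ be the $C^1$ solution of $\D f=-E\cdot\nabla M$, $f(0)=f_0$, and define
\begin{equation}\label{defg}
f_\lin(t,x,v):=-\int_0^tE(s,x-(t-s)v)\cdot\nabla M(v)\,ds,\qquad g:=f-f_\lin.
\end{equation}
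On bounded time intervals these functions and their $(x,v)$-gradients are $O(\ip{v}^{-5})$. We have
\begin{equation}\label{eqg}
\D_0g=-\dv_v(Ef),\qquad g(0)=f_0.
\end{equation}
For a weight $\chi(v)$ let $N_\chi:=\int\chi g\,dv$. We write $N$ for the moment with $\chi=1$ and $J$ for the moment with $\chi=v$. By \eqref{eqg},
\begin{equation}\label{cont}
\partial_tN+\dv J=0.
\end{equation}
Integration by parts in $v$ gives
\begin{equation}\label{linresp}
\int\wh{f_\lin}(t,k,v)\,dv=-\int_0^t(t-s)\wh M((t-s)k)\,\wh{\dv E}(s,k)\,ds.
\end{equation}
Hence the density of a solution of \eqref{eqf} satisfies
\begin{equation}\label{volterra}
\wh\rho(t,k)+\int_0^t(t-s)\wh M((t-s)k)\wh\rho(s,k)\,ds=\wh N(t,k).
\end{equation}

\subsection{Solving the Volterra equation}
Throughout, $b=uk_1$. Let $d=(1+8b^2)^{1/2}$ and
\begin{equation}\label{roots}
\Gamma^2=b^2\,\frac{3-d}{d+1},\qquad\Omega^2=\frac{(d+1)(d+3)}8,\qquad\alpha=\frac{(d-1)^2}{4d}=\frac{16b^4}{d(d+1)^2}.
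\end{equation}
We take $\Omega>0$. We take $\Gamma\ge0$ if $|b|\le1$, and $\Gamma\in i\R_+$ otherwise. One checks that $\Gamma^2+\Omega^2=d$ and $b^2-\Gamma^2=d\alpha$. In particular $\Re\Gamma\le1$, and $\Re\Gamma<|b|$ for $b\neq0$. For $|b|\le1/2$,
\begin{equation}\label{smallb}
|b|-\Gamma=|b|^3c_1(b),\qquad\alpha/\Gamma=|b|^3c_2(b),\qquad\Omega=1+O(b^2),
\end{equation}
where $c_1,c_2$ are smooth and positive, $c_1(0)=2$ and $c_2(0)=4$.

\begin{lemma}\label{resolvent}
The solution of \eqref{volterra} is
\begin{equation}\label{rhoformula}
\wh\rho(t,k)=\wh N(t,k)+\int_0^te^{-\tau|k|}\Rc(\tau,b)\wh N(t-\tau,k)\,d\tau,
\end{equation}
where
\[
\Rc(\tau,b):=\alpha\,\frac{\sinh\Gamma\tau}{\Gamma}-(1+\alpha)\frac{\sin\Omega\tau}{\Omega}.
\]
Moreover
\begin{equation}\label{Rbound}
|\Rc|+|b\,\partial_b\Rc|\lesssim\ip{\tau}^3(1+\tau|b|)e^{\tau\Re\Gamma}.
\end{equation}
\end{lemma}

\begin{proof}
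We have $\wh M(k)=e^{-|k|}\cos b$. With $z=\lambda+|k|$, the Laplace transform in time turns the left side of \eqref{volterra} into multiplication by
\[
1+\frac{z^2-b^2}{(z^2+b^2)^2}=\frac{(z^2-\Gamma^2)(z^2+\Omega^2)}{(z^2+b^2)^2}.
\]
The reciprocal of this function is
\[
1+\frac\alpha{z^2-\Gamma^2}-\frac{1+\alpha}{z^2+\Omega^2},
\]
which gives \eqref{rhoformula}.

For $|b|\le2$ the functions $\alpha,\Omega,\Gamma^2$ are smooth in $b$. Also $\sinh(\Gamma\tau)/\Gamma$ is an entire function of $\Gamma^2$, with derivative $O(\tau^3e^{\tau\Re\Gamma})$. For $|b|\ge2$ the number $\Gamma$ is imaginary, and $\alpha,|\Gamma|,\Omega$ are symbols of order one comparable to $|b|$. In both cases \eqref{Rbound} follows.
\end{proof}

\begin{remark}\label{unstable}
If $u>1$, then \eqref{smallb} shows that $\Gamma>|k|$ on a nonempty open set of small frequencies near the $k_1$ axis. Let $f_0=a_0(x)e^{-|v|^2}$, where $\wh{a_0}\in C_c^\infty$ is supported in this set. For the linearized equation, $\wh N=\pi^{3/2}\wh{a_0}\,e^{-t^2|k|^2/4}$. By \eqref{rhoformula}, $|\wh\rho(t,k)|$ grows like $e^{(\Gamma-|k|)t}$ wherever $\wh{a_0}\neq0$.
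\end{remark}

\subsection{Decomposition of the field}
Starting from a field $E$, we compute $N$ and then define $\rho$ by \eqref{rhoformula}. We split the new field as
\begin{equation}\label{newfield}
\nabla\Delta^{-1}\rho=\nabla\psi'+H'.
\end{equation}
Here $\psi'$ is the potential of the low-frequency part of the first term of $\Rc$:
\begin{equation}\label{defpsi}
\wh{\psi'}(t,k):=a(k)\int_0^t\big(e^{-\tau q}-e^{-\tau\wt q}\big)\,|k|\,\wh N(t-\tau,k)\,d\tau,
\end{equation}
\[
a(k):=-\frac{\zeta(k)\,\alpha}{2\Gamma|k|^3},\qquad q:=|k|-\Gamma,\qquad\wt q:=|k|+\Gamma.
\]

\subsection{Norms and the main proposition}

\begin{definition}\label{adm}
Let $\psi\in C^1([0,\infty);L^2)$ be a real function with $\psi(0)=0$ and $\wh\psi(t)$ supported in $|k|\le1$. Let $H\in C([0,\infty);L^2)$ be a real vector field. Set
\[
E:=\nabla\psi+H,\qquad G:=(H,\nabla_\perp\psi,\partial_t\psi).
\]
The pair $(\psi,H)$ is \emph{$\eps$-admissible} if, for all $t\ge0$, $r\in[p_*,\infty]$ and $j\in\{0,1,2\}$,
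\begin{equation}\label{boot}
\begin{gathered}
\|\nabla^j\psi(t)\|_r\le\eps\ip{t}^{-j/3-\iota(r)+\delta},\qquad\|\nabla^2H(t)\|_4\le\eps,\\
\|G(t)\|_r+\ip{t}\|\nabla G(t)\|_r\le\eps\ip{t}^{-\iota(r)+\delta}.
\end{gathered}
\end{equation}
\end{definition}

By interpolation, $E$ and $G$ then belong to $C([0,\infty);C^1_b)$. So the construction above applies to $E$, and we set $\mathfrak F(\psi,H):=(\psi',H')$.

\begin{proposition}\label{main}
There are $\eps_1>0$ and $C_0\ge1$ with the following property. If $f_0$ satisfies \eqref{data}, $\eps_0\le\eps\le\eps_1$, and $(\psi,H)$ is $\eps$-admissible, then $\mathfrak F(\psi,H)$ is $C_0(\eps_0+\eps^2)$-admissible.
\end{proposition}

In Sections \ref{secprelim}--\ref{seclin} we assume the hypotheses of this proposition, and we write $\mu:=\eps_0+\eps^2$.

\section{Preliminary estimates}\label{secprelim}

\subsection{Bounds on the field}
Define
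\[
\wt G:=(G,\psi E),\qquad B:=|\nabla\wt G|+\ip{t}^{-1}|\wt G|,\qquad P:=|\psi E|+\ip{t}|\nabla(\psi E)|.
\]

\begin{lemma}\label{fields}
We have $\|E(t)\|_{p_*}\lesssim\eps$ and
\begin{align}
\|\nabla E(t)\|_r&\lesssim\eps\ip{t}^{-2/3-\iota(r)+\delta},&\|B(t)\|_r&\lesssim\eps\ip{t}^{-1-\iota(r)+\delta},&&r\in[p_*,\infty],\label{f1}\\
\|E(t)\|_r&\lesssim\eps\ip{t}^{-1/3-\iota(r)+\delta},&\|\wt G(t)\|_r&\lesssim\eps\ip{t}^{-4/9-\iota(r)+\delta},&&r\in[2,\infty],\label{f2}\\
\|P(t)\|_r&\lesssim\eps^2\ip{t}^{-4/3-\iota(r)+2\delta},&&&&r\in[1,\infty].\label{f3}
\end{align}
\end{lemma}

\begin{proof}
The bounds on $\|E\|_{p_*}$ and $\nabla E$ are immediate from \eqref{boot}. For $2\le r<\infty$ we use $\|G\|_r\lesssim\|\nabla G\|_p$ with $1/p=1/r+1/3$, so that $\iota(p)=\iota(r)-5/9$. For $r=\infty$ we use $\|G\|_\infty\lesssim\|\nabla G\|_2^{1/3}\|\nabla G\|_4^{2/3}$. This proves \eqref{f2} for $G$, and hence for $E$.

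The bound \eqref{f3} follows for $r=\infty$ by multiplying $L^\infty$ bounds, and for $r=1$ from H\"older's inequality with exponents $p_*,r_*$. The other values of $r$ follow by interpolation. Finally, \eqref{f3} controls the contribution of $\psi E$ to $B$ and $\wt G$.
\end{proof}

In particular
\begin{equation}\label{sup}
\|E(t)\|_\infty\lesssim\eps\ip{t}^{-2+\delta},\qquad\|\nabla E(t)\|_\infty\lesssim\eps\ip{t}^{-7/3+\delta}.
\end{equation}

\subsection{Characteristics and dispersive estimates}
Given $(t,x,v)$, let $(X(s),V(s))$, $s\ge0$, solve
\[
\dot X=V,\qquad\dot V=E(s,X),\qquad(X(t),V(t))=(x,v).
\]
The flow preserves Lebesgue measure, and $|V(s)-v|\lesssim\eps$ by \eqref{sup}. Thus $\ip{V(s)}\approx\ip{v}$; we use this without comment. For $s\ne t$ let $\bar v:=(X(s)-x)/(s-t)$ be the average velocity between the times $s$ and $t$.

\begin{lemma}\label{char}
For $s\neq t$ the map $v\mapsto\bar v$ is a $C^1$ diffeomorphism of $\R^3$, and $|\bar v-v|+|\partial_v\bar v-I|\lesssim\eps$. If $s<t$, then
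\begin{equation}\label{dXV}
|\partial_vX(s)|\le2(t-s),\qquad|\partial_vV(s)|\lesssim1+\frac{t-s}{\ip{s}},
\end{equation}
and
\begin{equation}\label{defl}
|V(s)-v|+|\bar v-v|+|\det\partial_v\bar v-1|\lesssim\Theta(s),
\end{equation}
where
\begin{equation}\label{Theta}
\Theta(s):=\int_s^t\big(|E|+(\tau-s)|\nabla E|\big)(\tau,X(\tau))\,d\tau\lesssim\eps(t-s)\ip{s}^{-4/3+\delta}.
\end{equation}
\end{lemma}

\begin{proof}
The matrix $\xi=\partial_vX$ satisfies
\[
\xi(s)=(s-t)I+\int_t^s(s-\tau)\nabla E(\tau,X(\tau))\,\xi(\tau)\,d\tau.
\]
For $\tau$ between $s$ and $t$,
\[
\frac{|s-\tau|\,|t-\tau|}{|t-s|}\le\min\{|s-\tau|,|t-\tau|\}\le\tau.
\]
Since $\int_0^\infty\tau\|\nabla E(\tau)\|_\infty\,d\tau\lesssim\eps$, we obtain $|\xi(s)|\le2|t-s|$ and then
\[
|\partial_v\bar v-I|\le2\Big|\int_s^t\min\{|s-\tau|,|t-\tau|\}\,|\nabla E(\tau,X(\tau))|\,d\tau\Big|\lesssim\eps.
\]
So $v\mapsto\bar v$ is a diffeomorphism. The remaining bounds follow from \eqref{sup}, from the formula $\partial_vV(s)=I-\int_s^t\nabla E\,\xi\,d\tau$, and from the fact that $\bar v$ is an average of $V$.
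\end{proof}

Let $\omega(v)=\ip{v}^{-3-\eta}$. For $0\le s<t$ and a function $\Phi$ on $\R^3$ define
\[
T_{s,t}\Phi(x):=\int_{\R^3}\omega(v)\,\Phi(X(s))\,dv.
\]
By a \emph{slab of width $L$} we mean a set $\{x:|x_1-c|\le L\}$ with $c\in\R$.

\begin{lemma}\label{disp}
(i) If $1\le p\le r\le\infty$, then $\|T_{s,t}\Phi\|_r\lesssim(t-s)^{-3(1/p-1/r)}\|\Phi\|_p$.

(ii) If $\Sigma$ is a slab of width $L$, then $\|T_{s,t}\Phi\|_{L^1(\Sigma)}\lesssim L(t-s)^{-1}\|\Phi\|_1$.

(iii) For $\theta\in\{0,1/4\}$ let
\[
\Lambda_\theta(t):=\int_0^t\ip{s}^{-\theta}\,T_{s,t}\big[(t-s)B(s)+|\wt G(s)|\big]\,ds.
\]
Then, for $r\in\{r_*,\infty\}$,
\begin{equation}\label{Lambda}
\|\Lambda_\theta(t)\|_r\lesssim\eps\ip{t}^{-3/2-\theta},\qquad\Big\|\int_0^tT_{s,t}B(s)\,ds\Big\|_r\lesssim\eps\ip{t}^{-41/20}.
\end{equation}
\end{lemma}

\begin{proof}
(i) The case $p=r=\infty$ holds because $\omega\in L^1$. The case $p=r=1$ holds because the flow preserves measure. The case $(p,r)=(1,\infty)$ follows from the change of variables $v\mapsto X(s)=x-(t-s)\bar v$. The rest follows by interpolation.

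(ii) We parametrize the characteristics by their values $(y,v')$ at time $s$. For fixed $y$ we use the average velocity $\bar v$ as the variable of integration, which Lemma \ref{char} allows. Then
\[
\|T_{s,t}\Phi\|_{L^1(\Sigma)}\lesssim\iint|\Phi(y)|\,\omega(\bar v)\,\mathbf 1_\Sigma(y+(t-s)\bar v)\,d\bar v\,dy\lesssim\frac L{t-s}\|\Phi\|_1.
\]

(iii) For $t\le2$ we use (i) with $p=r$. Let $t\ge2$, $j\in\{0,1\}$, and $\Phi=\Phi(s,x)$. We apply (i) with $p=p_*$ if $s\le t/2$, and with $1/p=(j+1)/3+1/r-\delta$ if $s\ge t/2$. This gives
\begin{multline*}
\int_0^t\ip{s}^{-\theta}(t-s)^j\|T_{s,t}\Phi(s)\|_r\,ds\\
\lesssim t^{j-3+6\delta}\int_0^{t/2}\|\Phi(s)\|_{p_*}\,ds+t^{3\delta-\theta}\sup_{t/2\le s\le t}\|\Phi(s)\|_p,
\end{multline*}
where $p\ge3/(j+1)$. By Lemma \ref{fields}, $\int_0^t\|B\|_{p_*}\,ds\lesssim\eps$ and $\int_0^t\|\wt G\|_{p_*}\,ds\lesssim\eps t$.

For $(\Phi,j)=(B,1)$ and $(\Phi,j)=(|\wt G|,0)$ the right side is therefore
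\[
\lesssim\eps t^{-2+6\delta}+\eps t^{-14/9+4\delta-\theta}\lesssim\eps t^{-3/2-\theta}.
\]
For $(\Phi,j)=(B,0)$ and $\theta=0$ it is $\lesssim\eps t^{-3+6\delta}+\eps t^{-19/9+4\delta}\lesssim\eps t^{-41/20}$.
\end{proof}

\subsection{Anisotropic multipliers}
For a function $m(k)$ that is smooth off the coordinate planes, we write $m=\Oc(W)$ if $|k^\nu\partial_k^\nu m(k)|\lesssim W(k)$ there for all $\nu\in\{0,1\}^3$. The Marcinkiewicz multiplier theorem \cite[Chapter IV, \S6]{St} states that if $m=\Oc(1)$, then $m(D)$ is bounded on $L^p(\R^3)$ for $1<p<\infty$.

Let $q_0(k):=|k_\perp|^2/|k|+|k|^3$. For $|k|\le1/2$,
\begin{equation}\label{q0}
q_0\le2|k|,\qquad|k|\le q_0^{1/3},\qquad|k_\perp|\le q_0^{2/3},\qquad|k_1k_2k_3|\le q_0^{5/3}.
\end{equation}

\begin{lemma}\label{mult}
Let $\beta\in[0,1]$ and $c>0$. Assume that $m(\tau,\cdot)$ is supported in $|k|\le1/2$ and that $m=\Oc(\ip{\tau}^{-\beta}e^{-c\tau q_0})$ for $\tau\ge0$.

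(i) For $1<p\le r<\infty$ we have $\|m(\tau,D)\|_{L^p\to L^r}\lesssim_{p,r,c}\ip{\tau}^{-\beta-\iota(r)+\iota(p)}$.

(ii) If $\|\Phi(s)\|_p\le\ip{s}^{-1-\iota(p)}$ for all $s\in[0,t]$ and $p\in[1,\infty]$, and if $\|\Phi_0\|_1\le1$, then for $r\in[p_*,\infty]$
\[
\Big\|\int_0^tm(t-s,D)\Phi(s)\,ds\Big\|_r+\|m(t,D)\Phi_0\|_r\lesssim_c\ip{t}^{-\beta-\iota(r)+4\eta}.
\]
\end{lemma}

\begin{proof}
(i) Let $\sigma=1/p-1/r$. The multiplier $|k_1k_2k_3|^{-\sigma}$ maps $L^p$ to $L^r$, by the one-dimensional Hardy--Littlewood--Sobolev inequality in each variable and Minkowski's inequality. By \eqref{q0}, $|k_1k_2k_3|^\sigma m=\Oc(\ip{\tau}^{-\beta-5\sigma/3})$. We conclude by the Marcinkiewicz theorem.

(ii) First let $r\in[p_*,1/\eta]$. For $s\le t/2$ we use (i) with $1-1/p=\eta$. For $s\ge t/2$ we use (i) with $p=r$. The integral is then bounded by
\[
\ip{t}^{-\beta-\iota(r)+5\eta/3}\int_0^\infty\ip{s}^{-1-5\eta/3}ds+\ip{t}^{-1-\iota(r)}\int_0^t\ip{\tau}^{-\beta}d\tau\lesssim\ip{t}^{-\beta-\iota(r)+2\eta}.
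\]
The term with $\Phi_0$ is estimated by (i) with $1-1/p=\eta$, after a low-frequency projection of $\Phi_0$. For $r>1/\eta$ we use Bernstein's inequality and $\iota(r)-\iota(1/\eta)\le2\eta$.
\end{proof}

\section{Bounds on the nonlinear remainder}\label{secnonlin}

In this section we prove the following.

\begin{proposition}\label{moments}
(i) If $|\partial^\nu\chi(v)|\le\ip{v}^{2-\eta}$ for $|\nu|\le2$, then
\begin{equation}\label{Nbound}
\|N_\chi(t)\|_r+\ip{t}\|\nabla N_\chi(t)\|_r\lesssim\mu\ip{t}^{-\frac74(1-\frac1r)},\qquad r\in[1,\infty].
\end{equation}

(ii) For $r\in[1,\infty]$,
\begin{equation}\label{quad}
\Big\|\,|E(t)|\int|f(t)|\,dv\Big\|_r\lesssim\eps^2\ip{t}^{-1-\iota(r)},\qquad\|E\cdot\nabla_vf(t)\|_{L^1_{x,v}}\lesssim\eps^2\ip{t}^{-3/2}.
\end{equation}

(iii) If $\Sigma$ is a slab of width $L$ and $1\le L\le t$, then
\begin{equation}\label{slab}
\ip{t}\|\nabla N(t)\|_{L^1(\Sigma)}\lesssim\mu(L/t)^\gamma.
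\end{equation}
\end{proposition}

\subsection{Removing the derivative along the beams}
With $\ell=1+u^2+|v|^2$ we have
\[
M=\frac{\ell^2+4u^2v_1^2}{\pi^2(\ell^2-4u^2v_1^2)^2},\qquad\ell^2-4u^2v_1^2=\ip{v-ue_1}^2\ip{v+ue_1}^2.
\]
Hence $w:=v_1^{-1}\partial_{v_1}M$ is smooth, and $|\partial^\nu w|\lesssim_\nu\ip{v}^{-6}$. Moreover
\[
E\cdot\nabla M=\D_0(w\psi)+S,\qquad S:=H\cdot\nabla M+\nabla_\perp\psi\cdot(\nabla_\perp M-v_\perp w)-w\,\partial_t\psi.
\]
Let $h:=f+w\psi$ and $h_\lin:=f_\lin+w\psi$. Then $g=h-h_\lin$ and, since $\psi(0)=0$,
\begin{equation}\label{eqh}
\D h=Q-S,\qquad h(0)=f_0,\qquad\D_0h_\lin=-S,\qquad h_\lin(0)=0,
\end{equation}
where $Q:=\psi E\cdot\nabla w$. Both $S$ and $Q$ are finite sums of products of a component of $\wt G(t,x)$ and a function of $v$. These functions of $v$ and their first two derivatives are $O(\ip{v}^{-5})$.

\begin{lemma}\label{dvh}
Along the characteristic through $(t,x,v)$,
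\begin{equation}\label{dvh1}
\ip{v}^5|\nabla_vh(t,x,v)|\lesssim\ip{t}f_0^*(X(0))+\int_0^t\big[(t-\tau)B+|\wt G|\big](\tau,X(\tau))\,d\tau.
\end{equation}
Consequently
\begin{equation}\label{dvh2}
\Big\|\int\ip{v}^{2-\eta}|\nabla_vh(t,\cdot,v)|\,dv\Big\|_{r_*}\lesssim\eps\ip{t}^{-3/2}.
\end{equation}
\end{lemma}

\begin{proof}
We differentiate
\begin{equation}\label{duhamel}
h(t,x,v)=f_0(X(0),V(0))+\int_0^t(Q-S)(\tau,X(\tau),V(\tau))\,d\tau
\end{equation}
in $v$ and use \eqref{dXV}. This gives \eqref{dvh1}. The integral in \eqref{dvh2} is then $\lesssim\ip{t}T_{0,t}f_0^*+\Lambda_0(t)$. By Lemma \ref{disp},
\begin{equation}\label{Tdata}
\|T_{0,t}f_0^*\|_r\lesssim\eps_0\ip{t}^{-3(1-1/r)},\qquad r\in[1,\infty],
\end{equation}
and \eqref{dvh2} follows from \eqref{Lambda}.
\end{proof}

\subsection{Proof of Proposition \ref{moments}}

\textbf{Step 1: a pointwise bound.}
The vector fields $Z_i=\ip{t}\partial_{x_i}+\partial_{v_i}$ commute with $\D_0$, and
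\begin{equation}\label{Zmom}
\ip{t}\,\partial_{x_i}N_\chi=\int\chi\,Z_ig\,dv+N_{\partial_i\chi}.
\end{equation}
Let $U\in\{\mathrm{Id},Z_1,Z_2,Z_3\}$. By \eqref{eqh},
\[
\D(Uh)=UQ-US-\vartheta,\qquad\D_0(Uh_\lin)=-US,
\]
where $\vartheta=0$ if $U=\mathrm{Id}$, and $\vartheta=\ip{t}\,\partial_{x_i}E\cdot\nabla_vh$ if $U=Z_i$. These identities are understood along characteristics. In that form they follow by differentiating the Duhamel formulas, and they require only $C^1$ regularity.

We integrate the two equations along their characteristics. In the contribution of $h_\lin$ we call the velocity variable $\bar v$ and substitute $\bar v=\bar v(v)$, so that $x-(t-s)\bar v=X(s)$. We obtain
\begin{align*}
\int\chi\,Ug\,dv={}&\int\chi(v)(Uf_0)(X(0),V(0))\,dv+\int_0^t\!\!\int\chi(v)(UQ-\vartheta)(s,X(s),V(s))\,dv\,ds\\
&-\int_0^t\!\!\int\big[\chi(v)(US)(s,X(s),V(s))-\chi(\bar v)(US)(s,X(s),\bar v)\det\partial_v\bar v\big]\,dv\,ds.
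\end{align*}
We have $|UQ|\lesssim\ip{v}^{-5}P$ and $|US|+|\nabla_vUS|\lesssim\ip{v}^{-5}\ip{s}B$. By \eqref{defl}, the square bracket is $\lesssim\omega(v)\ip{s}B(s,X(s))\Theta(s)$.

This uses only one derivative of $\chi$, so it applies to $\partial_i\chi$ as well. By \eqref{Zmom},
\begin{equation}\label{pointwise}
|N_\chi(t,x)|+\ip{t}|\nabla N_\chi(t,x)|\lesssim T_{0,t}f_0^*+I_1+I_2+I_3,
\end{equation}
where
\begin{align*}
I_1&:=\int_0^t\!\!\int\omega(v)\,P(s,X(s))\,dv\,ds,\\
I_2&:=\int_0^t\!\!\int\omega(v)\,\ip{s}B(s,X(s))\,\Theta(s)\,dv\,ds,\\
I_3&:=\int_0^t\!\!\int\omega(v)\,\ip{s}|\nabla E(s,X(s))|\,\ip{v}^5|\nabla_vh(s,X(s),V(s))|\,dv\,ds.
\end{align*}
The first term in \eqref{pointwise} is controlled by \eqref{Tdata}.

\textbf{Step 2: $L^1$ bounds.}
For $0\le s_0\le t$ let $I_n^{s_0}$ denote the part of $I_n$ with $s\ge s_0$. By \eqref{f3}, $\|I_1^{s_0}\|_1\lesssim\eps^2\ip{s_0}^{-1/3+2\delta}$.

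In $I_3$ we parametrize the characteristics by their values at time $s$. Then \eqref{f1} and \eqref{dvh2} give
\[
\|I_3^{s_0}\|_1\lesssim\int_{s_0}^t\ip{s}\|\nabla E(s)\|_{p_*}\,\eps\ip{s}^{-3/2}\,ds\lesssim\eps^2\int_{s_0}^t\ip{s}^{-7/6}\,ds.
\]
In $I_2$ we insert the definition of $\Theta$ and parametrize the characteristics by their values at the time $\tau\ge s$. Using $\ip{s}\le\ip{\tau}$ and \eqref{Lambda}, we find
\begin{align*}
\|I_2^{s_0}\|_1&\lesssim\int_{s_0}^t\ip{\tau}\Big(\|\nabla E(\tau)\|_{p_*}\|\Lambda_0(\tau)\|_{r_*}+\|E(\tau)\|_{p_*}\Big\|\int_0^\tau T_{s,\tau}B(s)\,ds\Big\|_{r_*}\Big)d\tau\\
&\lesssim\eps^2\int_{s_0}^t\big(\ip{\tau}^{-7/6}+\ip{\tau}^{-21/20}\big)\,d\tau.
\end{align*}
Therefore
\begin{equation}\label{tail}
\|I_1^{s_0}+I_2^{s_0}+I_3^{s_0}\|_1\lesssim\eps^2\ip{s_0}^{-1/20}.
\end{equation}
With $s_0=0$ this proves \eqref{Nbound} for $r=1$.

\textbf{Step 3: $L^\infty$ bounds.}
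We use Lemma \ref{disp}(i) with $p=1$ for $s\le t/2$ and with $p=\infty$ for $s\ge t/2$ (or for all $s$, if $t\le2$). Together with \eqref{f3} this gives $\|I_1\|_\infty\lesssim\eps^2\ip{t}^{-2+2\delta}$.

By \eqref{Theta}, $\ip{s}\Theta(s)\lesssim\eps(t-s)\ip{s}^{-1/4}$. Hence $I_2\lesssim\eps\Lambda_{1/4}(t)$.

In $I_3$ we bound $\nabla E$ by \eqref{sup}, and we apply \eqref{dvh1} at the point $(s,X(s),V(s))$. Since $\int_\tau^t\ip{s}^{-4/3+\delta}ds\lesssim\ip{\tau}^{-1/4}$, we get
\[
I_3\lesssim\eps\ip{t}^{2/3+\delta}\,T_{0,t}f_0^*+\eps\Lambda_{1/4}(t).
\]
By \eqref{Tdata} and \eqref{Lambda}, $\|I_1+I_2+I_3\|_\infty\lesssim\eps^2\ip{t}^{-7/4}$. This proves \eqref{Nbound} for $r=\infty$, and (i) follows by interpolation.

\textbf{Step 4: proof of (ii).}
Let $n=\int|f|\,dv$. Since $\D f=-E\cdot\nabla M$,
\[
n(t)\lesssim T_{0,t}f_0^*+\int_0^tT_{s,t}|E(s)|\,ds.
\]
By \eqref{f2}, $\|E(s)\|_2+\|E(s)\|_\infty\lesssim\eps\ip{s}^{-7/6+\delta}$. Lemma \ref{disp}(i) then gives $\|n(t)\|_2\lesssim\eps$ and
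\[
\|n(t)\|_\infty\lesssim\eps_0\ip{t}^{-3}+\eps\int_0^t\ip{t-s}^{-3/2}\ip{s}^{-7/6+\delta}\,ds\lesssim\eps\ip{t}^{-7/6+\delta}.
\]
So $\|En\|_1\lesssim\eps^2\ip{t}^{-7/6+\delta}$ and $\|En\|_\infty\lesssim\eps^2\ip{t}^{-19/6+2\delta}$. The first bound in \eqref{quad} follows by interpolation.

For the second we write $\nabla_vf=\nabla_vh-\psi\nabla w$. We then use $\|E\|_{p_*}\lesssim\eps$, the bound \eqref{dvh2}, and $\|\psi\|_{r_*}\lesssim\eps\ip{t}^{-3/2}$.

\textbf{Step 5: proof of (iii).}
By Lemma \ref{disp}(ii), $\|T_{0,t}f_0^*\|_{L^1(\Sigma)}\lesssim\eps_0L/t$. Let $s_0=\frac12(t/L)^{1/7}$, so that $s_0\le t/2$. By \eqref{tail}, the times $s\ge s_0$ contribute $O(\eps^2(L/t)^\gamma)$.

Now fix $s\le s_0$. The integrand of $I_1$ contributes $O(\eps^2L/t)$, by Lemma \ref{disp}(ii). The integrands of $I_2$ and $I_3$ have the form $\int\omega\,\Phi(X(s))\,\Psi(x,v)\,dv$, with
\[
(\Phi,\Psi)=\big(\ip{s}B(s),\ \Theta(s)\big)\quad\text{or}\quad(\Phi,\Psi)=\big(\ip{s}|\nabla E(s)|,\ \ip{v}^5|\nabla_vh(s,X(s),V(s))|\big).
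\]
In both cases $\|\Phi\|_{p_*}\lesssim\eps\ip{s}$. Also $\|\Psi\|_{L^{r_*}(\omega\,dx\,dv)}\lesssim\eps\ip{s}$. This follows from \eqref{Theta}, \eqref{dvh1}, Minkowski's inequality, preservation of measure and Lemma \ref{fields}. By H\"older's inequality and Lemma \ref{disp}(ii) applied to $\Phi^{p_*}$,
\[
\int_\Sigma\int\omega\,\Phi(X(s))\,\Psi\,dv\,dx\lesssim(L/t)^{1/p_*}\,\eps^2\ip{s}^2.
\]
Thus the times $s\le s_0$ contribute $\lesssim\eps^2\ip{s_0}^3(L/t)^{1/p_*}\lesssim\eps^2(L/t)^{1/2}$. This proves \eqref{slab}.\qed

\section{Bounds on the slow potential and on the rest of the field}\label{seclin}

We now prove Proposition \ref{main}. Since $\frac74(1-1/r)\ge\iota(r)$, the bound \eqref{Nbound} implies
\begin{equation}\label{Nweak}
\|N_\chi(s)\|_r+\ip{s}\|\nabla N_\chi(s)\|_r\lesssim\mu\ip{s}^{-\iota(r)},\qquad r\in[1,\infty].
\end{equation}

We first check the continuity required in Definition \ref{adm}. By \eqref{cont},
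\begin{equation}\label{calN}
\nabla\Delta^{-1}N(t)=\nabla\Delta^{-1}N(0)-\int_0^t\nabla\Delta^{-1}\dv J(s)\,ds.
\end{equation}
So $\nabla\Delta^{-1}N\in C([0,\infty);L^2)$. By \eqref{rhoformula}, \eqref{Rbound} and \eqref{defpsi}, the functions $\psi',\partial_t\psi',H'$ are also continuous in $L^2$, and
\begin{equation}\label{L2map}
\|\psi'(t)\|_2+\|\partial_t\psi'(t)\|_2+\|H'(t)\|_2\lesssim_T\sup_{s\le t}\|\nabla\Delta^{-1}N(s)\|_2,\qquad t\le T.
\end{equation}
It remains to prove \eqref{boot} for $(\psi',H')$, with $\eps$ replaced by $C_0\mu$.

\subsection{The slow potential}
Let $|k|\le1/2$. By \eqref{smallb}, $a=\Oc(1)$ and
\begin{equation}\label{qformula}
q=\frac{|k_\perp|^2}{|k|+|k_1|}+(1-u)|k_1|+|b|^3c_1(b).
\end{equation}
Each of the three terms is nonnegative and is $\Oc$ of itself, so $q=\Oc(q)$. The last two terms add up to at least a fixed multiple of $|k_1|^3$, uniformly in $u\in[0,1]$. Hence $q\gtrsim q_0$. Similarly $\wt q=\Oc(\wt q)$ and $\wt q\ge|k|\gtrsim q_0$. Thus, for some $c>0$,
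\begin{equation}\label{expq}
e^{-\tau q},\ e^{-\tau\wt q}=\Oc(e^{-c\tau q_0}),\qquad qe^{-\tau q},\ \wt qe^{-\tau\wt q}=\Oc(\ip{\tau}^{-1}e^{-c\tau q_0}).
\end{equation}

In \eqref{defpsi} we write $|k|\wh N=-i|k|^{-1}k\cdot\wh{\nabla N}$. The kernel vanishes at $\tau=0$, so differentiating in $t$ produces no boundary term. By \eqref{q0} and \eqref{expq}, each function below is an integral of the type in Lemma \ref{mult}(ii), with $\Phi=\nabla N$ and with the following value of $\beta$:
\[
\nabla^j\psi':\ \beta=\frac j3,\qquad\nabla_\perp\psi':\ \beta=\frac23,\qquad\nabla\nabla_\perp\psi',\ \partial_t\psi',\ \nabla\partial_t\psi':\ \beta=1.
\]
Since $4\eta<\delta$, Lemma \ref{mult} and \eqref{Nweak} give all the bounds in \eqref{boot} that involve $\psi'$.

\subsection{High frequencies}
Write $H'=H^{\rm hi}+H^{\rm lo}$, where $H^{\rm hi}=(1-\zeta(D))\nabla\Delta^{-1}\rho$. Recall that $\Re\Gamma\le1$, that $\Re\Gamma<|b|$ for $b\neq0$, and that $|b|\le|k|$. By compactness, $|k|-\Re\Gamma\gtrsim|k|$ for $|k|\ge1/4$. So \eqref{Rbound} gives
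\[
(1-\zeta)e^{-\tau|k|}\Rc(\tau,b)=\Oc(e^{-c\tau}).
\]
By \eqref{rhoformula} and the Marcinkiewicz theorem, for $r\in[p_*,1/\eta]$,
\[
\|H^{\rm hi}(t)\|_{W^{2,r}}\lesssim\|\nabla N(t)\|_r+\int_0^te^{-c\tau}\|\nabla N(t-\tau)\|_r\,d\tau\lesssim\mu\ip{t}^{-1-\iota(r)}.
\]
For $r>1/\eta$ we use the embedding $W^{2,1/\eta}\subset W^{1,r}$, at the cost of a factor $\ip{t}^{2\eta}$. This gives the required bounds for $H^{\rm hi}$.

\subsection{The plasma oscillations}
Fix $t$. Let $\lambda_\pm=|k|\mp i\Omega$, so that $\lambda_\pm^{-1}=\Oc(1)$ for $|k|\le1/2$, and define
\[
W_\pm[\Phi]:=\int_0^te^{-(t-s)\lambda_\pm}\wh\Phi(s)\,ds.
\]
By \eqref{rhoformula}, \eqref{newfield} and \eqref{defpsi},
\begin{equation}\label{Hlo}
\wh{H^{\rm lo}}(t)=-\frac{ik\,\zeta(k)}{|k|^2}\Big(\wh N(t)-\frac{1+\alpha}{2i\Omega}\big(W_+[N]-W_-[N]\big)\Big).
\end{equation}
We will apply the integration by parts formula
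\begin{equation}\label{ibp}
W_\pm[\Phi]=\lambda_\pm^{-1}\big(\wh\Phi(t)-e^{-t\lambda_\pm}\wh\Phi(0)-W_\pm[\partial_s\Phi]\big)
\end{equation}
twice. Our bounds do not control the full second moment of $g$, so we truncate at velocities of size $R:=\ip{t}$. Set
\[
J_1:=N_{v\zeta(v/R)},\qquad J_2:=J-J_1,\qquad\Pi:=N_{v\otimes v\,\zeta(v/R)}.
\]
By \eqref{eqg},
\begin{equation}\label{momentum}
\partial_sN=-\dv J_1-\dv J_2,\qquad\partial_sJ_1=-\dv\Pi+\Xi,\qquad|\Xi|\lesssim|E|\int|f|\,dv.
\end{equation}

The weights defining $J_1$, $J_2$ and $\Pi$ satisfy the hypothesis of Proposition \ref{moments}(i) up to factors $O(1)$, $O(R^{-1+\eta})$ and $O(R^\eta)$ respectively. By \eqref{Nweak} and \eqref{quad}, for $s\le t$ and $p\in[1,\infty]$,
\begin{equation}\label{sources}
\|J_2(s)\|_p+\|\dv\Pi(s)\|_p+\|\Xi(s)\|_p\lesssim\mu\ip{t}^\eta\ip{s}^{-1-\iota(p)}.
\end{equation}

Next, neutrality gives $\wh N(0,k)=\int(e^{-ik\cdot x}-1)N(0,x)\,dx$. Hence $N(0)=\dv Y$, where
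\[
Y(x)=-\int_0^1\theta^{-4}x\,N(0,x/\theta)\,d\theta,\qquad\|Y\|_1\le\||x|N(0)\|_1\lesssim\eps_0.
\]
Also $\|J_1(0)\|_1\lesssim\eps_0$.

We apply \eqref{ibp} to $N$, and then to $J_1$, using \eqref{momentum}. The total coefficient of $\wh N(t)$ inside the parentheses in \eqref{Hlo} becomes
\[
1-\frac{1+\alpha}{|k|^2+\Omega^2}=\Oc(|k|^2).
\]
Every other term carries a factor $k$. Therefore $\wh{H^{\rm lo}}(t)$ is a finite sum of multipliers of class $\Oc(1)$, supported in $|k|\le1/2$, applied to the following terms:
\[
\wh N(t),\ \wh{J_1}(t);\qquad e^{-t\lambda_\pm}\wh Y,\ e^{-t\lambda_\pm}\wh{J_1}(0);\qquad W_\pm[J_2],\ W_\pm[\dv\Pi],\ W_\pm[\Xi].
\]

The first group is bounded by \eqref{Nweak} and the Marcinkiewicz theorem, together with Bernstein's inequality if $r>1/\eta$. For the other two groups we note that, for $|k|\le1/2$,
\[
e^{-\tau\lambda_\pm}=\Oc(e^{-c\tau q_0}),\qquad ke^{-\tau\lambda_\pm}=\Oc(\ip{\tau}^{-1}e^{-c\tau q_0}).
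\]
So Lemma \ref{mult}(ii) applies with $\beta=0$ to $H^{\rm lo}$ and with $\beta=1$ to $\nabla H^{\rm lo}$. Using \eqref{sources}, we conclude that
\[
\|H^{\rm lo}(t)\|_r+\ip{t}\|\nabla H^{\rm lo}(t)\|_r\lesssim\mu\ip{t}^{-\iota(r)+5\eta},\qquad r\in[p_*,\infty].
\]
Since $5\eta<\delta$, this is the required bound. The bound on $\|\nabla^2H^{\rm lo}\|_4$ follows from Bernstein's inequality. This completes the proof of Proposition \ref{main}.\qed

\section{Proofs of the main theorems}\label{secfinal}

\subsection{Existence, uniqueness and scattering}
Let $\eps=2C_0\eps_0$. If $\bar\eps$ is small, Proposition \ref{main} shows that $\mathfrak F$ maps the set of $\eps$-admissible pairs into itself.

Consider two such pairs, with fields $E$ and $E^\sharp$, and mark the quantities associated with the second by $\sharp$. Then
\[
\D(f-f^\sharp)=-(E-E^\sharp)\cdot\nabla_v(M+f^\sharp),
\]
and $|\nabla_v(M+f^\sharp)|\lesssim_T\ip{v}^{-5}$ on $[0,T]$ by \eqref{dvh1}. Using preservation of measure for $f-f^\sharp$, and \eqref{defg} for $f_\lin-f_\lin^\sharp$, we obtain
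\begin{equation}\label{lip}
\Big\|\int\ip{v}\big(|f-f^\sharp|+|f_\lin-f_\lin^\sharp|\big)(t)\,dv\Big\|_2\lesssim_T\int_0^t\|(E-E^\sharp)(s)\|_2\,ds.
\end{equation}

Let $\varrho(t)$ be the $L^2$ distance between the triples $(\psi,\partial_t\psi,H)(t)$ of the two pairs, and let $\varrho'(t)$ be the same distance for their images under $\mathfrak F$. The estimates \eqref{calN} and \eqref{L2map} are linear, so together with \eqref{lip} they give
\[
\varrho'(t)\lesssim_T\int_0^t\varrho(s)\,ds,\qquad t\le T.
\]
Hence the iterates $\mathfrak F^n(0,0)$ converge in this distance, uniformly on bounded time intervals. The limit $(\psi,H)$ is $\eps$-admissible by lower semicontinuity of the norms, and it is a fixed point of $\mathfrak F$.

For the fixed point, $E=\nabla\Delta^{-1}\rho$ where $\rho$ solves \eqref{volterra}. Comparing with \eqref{linresp} gives $\rho=N+\int f_\lin\,dv=\int f\,dv$. Thus $f$ solves \eqref{eqf}.

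To prove uniqueness, take any other solution in the stated class. The bound \eqref{lip} for the difference of the two solutions remains valid, since it requires the gradient bound for only one of them. The continuity equation gives
\[
\partial_t(E-E^\sharp)=-\nabla\Delta^{-1}\dv\int v(f-f^\sharp)\,dv,
\]
and Gr\"onwall's inequality shows that the solutions coincide.

From now on $f$ is this solution, and $\mu\lesssim\eps_0$. By \eqref{eqg} and \eqref{quad} there is $g_\infty\in L^1_{x,v}$ such that
\begin{equation}\label{ginfty}
\|g(t,x+tv,v)-g_\infty\|_{L^1_{x,v}}\lesssim\eps_0^2\ip{t}^{-1/2},\qquad\|g_\infty-f_0\|_{L^1_{x,v}}\lesssim\eps_0^2.
\end{equation}
By \eqref{sup}, $|g|\lesssim\eps_0$. So the convergence also holds in $L^2$, at the rate $\eps_0\ip{t}^{-1/4}$. Moreover
\[
f_\lin(t,x+tv,v)=-\int_0^tE(s,x+sv)\cdot\nabla M(v)\,ds
\]
converges in $L^2_{x,v}$ at the rate $\eps_0\ip{t}^{-1/6+\delta}$, by \eqref{f2}. This proves \eqref{scat}.

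\subsection{Sharp decay}
The bounds \eqref{boot} and \eqref{f2} give
\begin{equation}\label{Hsmall}
\|H(t)\|_\infty\lesssim\eps_0\ip{t}^{-19/9+\delta},\qquad\|\nabla H(t)\|_\infty\lesssim\eps_0\ip{t}^{-8/3+\delta}.
\end{equation}
These rates are better than those in \eqref{decay}. It remains to remove the loss $\ip{t}^\delta$ from the bounds for $\psi$.

\begin{lemma}\label{fourier}
If $1\le L\le s$ and $k_\perp\in\R^2$, then
\[
\int_\R\frac{|\wh{\nabla N}(s,k_1,k_\perp)|^2}{1+L^2k_1^2}\,dk_1\lesssim\frac{\eps_0^2}{Ls^2}\Big(\frac Ls\Big)^\gamma.
\]
\end{lemma}

\begin{proof}
Let $n(x_1)=\int e^{-ik_\perp\cdot x_\perp}\nabla N(s,x)\,dx_\perp$. The left side equals
\[
\frac\pi L\iint e^{-|x_1-x_1'|/L}\,n(x_1)\cdot\overline{n(x_1')}\,dx_1\,dx_1'.
\]
This is $\lesssim L^{-1}\|\nabla N(s)\|_1\sup_\Sigma\|\nabla N(s)\|_{L^1(\Sigma)}$, where the supremum is over slabs of width $L$. We conclude by \eqref{Nbound} and \eqref{slab}.
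\end{proof}

Let $K\ge1$ and $t\ge(2K)^{3/2}$, so that $Kt^{1/3}\le t/2$. In \eqref{defpsi} set $s=t-\tau$, and split $\psi=\psi_1+\psi_2+\psi_3$ according to the ranges
\[
0\le s\le Kt^{1/3},\qquad Kt^{1/3}\le s\le t/2,\qquad t/2\le s\le t.
\]
By \eqref{q0}, for $\tau\in[t/2,t]$, $|k|\le1/2$ and $0\le j\le3$,
\begin{equation}\label{envelope}
|k|^je^{-c\tau q_0}\lesssim t^{-j/3}(1+t^{1/3}|k_1|)^{-2}(1+t^{2/3}|k_\perp|)^{-3}.
\end{equation}

Let $j\in\{1,2\}$. Since $|\wh N|\lesssim\eps_0$, the bounds \eqref{expq} and \eqref{envelope} give
\begin{equation}\label{psi1}
\|\nabla^j\psi_1(t)\|_\infty\lesssim\eps_0\,Kt^{1/3}\,t^{-(j+1)/3}\,t^{-5/3}=\eps_0K\,t^{-(5+j)/3}.
\end{equation}
For $\psi_2$ we use \eqref{envelope}, the Cauchy--Schwarz inequality in $k_1$, and Lemma \ref{fourier} with $L=t^{1/3}$:
\begin{equation}\label{psi2}
\|\nabla^j\psi_2(t)\|_\infty\lesssim\eps_0\,t^{-(5+j)/3}\int_{KL}^\infty\Big(\frac Ls\Big)^{\gamma/2}\frac{ds}s\lesssim\eps_0K^{-\gamma/2}\,t^{-(5+j)/3}.
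\end{equation}
For $\psi_3$ we use Bernstein's inequality, Lemma \ref{mult}(i) with $p=r=1/\eta$, and the full strength of \eqref{Nbound}:
\begin{equation}\label{psi3}
\|\nabla^j\psi_3(t)\|_\infty\lesssim\eps_0\,t^{-1-\frac74(1-\eta)}\int_0^t\ip{\tau}^{-j/3}d\tau\lesssim\eps_0\,t^{-(5+j)/3-1/20}.
\end{equation}
Taking $K=1$ and using \eqref{Hsmall} proves \eqref{decay} for $t\ge3$. For $t\le3$ it follows from \eqref{sup}. This completes the proof of Theorem \ref{thm1}.\qed

\subsection{Proof of Theorem \ref{thm2}}

\textbf{Step 1: the amplitude.}
Let
\[
\nn(\sigma):=\iint g_\infty(x,v)e^{-i\sigma v_1}\,dx\,dv,\qquad\sigma\in\R,
\]
and define $\nn_0$ in the same way with $f_0$ in place of $g_\infty$. We have
\[
\wh N(s,k)=\iint g(s,x+sv,v)\,e^{-ik\cdot x-isk\cdot v}\,dx\,dv.
\]
So \eqref{ginfty} shows that
\begin{equation}\label{Nlimit}
\wh N(s,k)\to\nn(\sigma)\qquad\text{if }s\to\infty\text{ and }sk\to\sigma e_1.
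\end{equation}

Fix $\sigma_0\ge1$. In Lemma \ref{fourier} take $k_\perp=0$ and $L=s/\sigma_0$, and substitute $k_1=\sigma/s$. Letting $s\to\infty$, Fatou's lemma gives
\[
\int_{|\sigma|\le\sigma_0}|\sigma\,\nn(\sigma)|^2\,d\sigma\lesssim\eps_0^2\sigma_0^{1-\gamma}.
\]
By the Cauchy--Schwarz inequality on dyadic intervals,
\begin{equation}\label{ntail}
\int_{|\sigma|\ge\sigma_0}|\nn(\sigma)|\,d\sigma\lesssim\eps_0\,\sigma_0^{-\gamma/2}.
\end{equation}
In particular $\nn\in L^1(\R)$, and we define $A:=\int_0^\infty\nn(\sigma)\,d\sigma$.

The function $\nn_0$ also satisfies \eqref{ntail}, because $\|\sigma\nn_0\|_{L^2}\lesssim\eps_0$ by \eqref{data} and Plancherel's theorem. By \eqref{ginfty}, $|\nn-\nn_0|\lesssim\eps_0^2$. Hence
\[
|A-A_0|\lesssim\eps_0^2\sigma_0+\eps_0\sigma_0^{-\gamma/2}.
\]
The choice $\sigma_0=\eps_0^{-1/2}$ gives $|A-A_0|\lesssim\eps_0^{1+\gamma/4}$, which implies \eqref{amp}.

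\textbf{Step 2: the limit.}
By \eqref{Hsmall}, \eqref{psi2} and \eqref{psi3},
\begin{equation}\label{reduce}
\limsup_{t\to\infty}\ t^2\|E(t)-\nabla\psi_1(t)\|_\infty\lesssim\eps_0K^{-\gamma/2}.
\end{equation}
In the Fourier integral for $\nabla\psi_1$ we substitute
\[
k=(t^{-1/3}\kappa_1,\,t^{-2/3}\kappa_\perp),\qquad s=t^{1/3}\sigma,\qquad x=(t^{1/3}y_1,\,t^{2/3}y_\perp).
\]
This gives
\begin{multline*}
t^2\nabla\psi_1(t,x)=\frac1{(2\pi)^3}\int_{\R^3}e^{iy\cdot\kappa}\,i(t^{1/3}k)\,a(k)\,t^{1/3}|k|\\
\times\int_0^K\big(e^{-(t-s)q}-e^{-(t-s)\wt q}\big)\wh N(s,k)\,d\sigma\,d\kappa.
\end{multline*}

Now let $u=1$, fix $\kappa$ with $\kappa_1\ne0$ and $\sigma>0$, and let $t\to\infty$. By \eqref{smallb}, \eqref{qformula} and \eqref{Nlimit},
\begin{gather*}
t^{1/3}k\to\kappa_1e_1,\qquad a(k)\to-2,\qquad\wh N(s,k)\to\nn(\sigma\kappa_1),\\
(t-s)\wt q\to\infty,\qquad(t-s)q\to q_*(\kappa):=\frac{|\kappa_\perp|^2}{2|\kappa_1|}+2|\kappa_1|^3.
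\end{gather*}
By \eqref{envelope}, the integrand is dominated by $C\eps_0(1+|\kappa_1|)^{-2}(1+|\kappa_\perp|)^{-3}$. Therefore $t^2\nabla\psi_1$ converges, uniformly in $y$, to
\[
\frac{-2i\,e_1}{(2\pi)^3}\int_{\R^3}e^{iy\cdot\kappa}\,\kappa_1e^{-q_*(\kappa)}\Big(\int_0^{K|\kappa_1|}\nn(\sigma\operatorname{sgn}\kappa_1)\,d\sigma\Big)d\kappa.
\]

As $K\to\infty$ the inner integral converges boundedly, to $A$ if $\kappa_1>0$ and to $\overline A$ if $\kappa_1<0$. Finally,
\[
\int_{\R^2}e^{iy_\perp\cdot\kappa_\perp-|\kappa_\perp|^2/(2|\kappa_1|)}\,d\kappa_\perp=2\pi|\kappa_1|\,e^{-|\kappa_1||y_\perp|^2/2}.
\]
So the expression above tends to $\mathcal E_A(y)e_1$ as $K\to\infty$, uniformly in $y$. Together with \eqref{reduce}, this proves \eqref{asym}.\qed

\end{document}
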